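\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{a4wide,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ad}{ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}

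\title[Controllability of gravity water waves]{On the controllability of gravity water waves in Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the exact controllability, in Sobolev spaces, of the water wave equations without surface tension. The control is a pressure applied on part of the free surface. We show that, in a given time, the system cannot be controlled by arbitrarily small solutions unless the control region sweeps the whole domain, and that this condition is essentially sufficient. We then prove that in large time the system is locally exactly controllable from any fixed open set, in any dimension and for any depth. The pressure is used to carry every surface particle through the control region.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $d\ge1$, $\T^d=(\R/2\pi\mathbb Z)^d$ and $0<b\le\infty$. Let $T>0$ and let $\cO$ be a nonempty open subset of $Q=\T^d\times(0,T)$. We write $H^\sigma=H^\sigma(\T^d)$ and denote by $H^\sigma_0$ the subspace of functions with zero mean. We fix the integers
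\[
r=\lfloor d/2\rfloor+4,\qquad \ell=3r+1,\qquad \ell_0=4r+6 .
\]

We consider an incompressible, irrotational fluid that occupies the region $\{-b<z<\eta(x,t)\}$ and moves under gravity, normalized to $1$, without surface tension. If $\psi$ is the trace of the velocity potential on the free surface and $P$ is an exterior pressure, then
\begin{equation}\label{WW}
\left|\begin{array}{lcl}
\eta_t=G(\eta)\psi&\mbox{in}&Q,\\[1mm]
\psi_t+\eta+\cQ(\eta,\psi)=-P&\mbox{in}&Q,\\[1mm]
(\eta,\psi)(\cdot,0)=Z_0&\mbox{in}&\T^d .
\end{array}\right.
\end{equation}
Here $G(\eta)\psi=(\partial_z\phi-\nabla\eta\cdot\nabla\phi)|_{z=\eta}$, where $\phi$ is the harmonic extension of $\psi$ with $\partial_z\phi=0$ at the bottom (with finite energy if $b=\infty$), and
\[
B=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V=\nabla\psi-B\nabla\eta,\qquad
\cQ=\tfrac12|\nabla\psi|^2-\tfrac12(1+|\nabla\eta|^2)B^2 .
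\]
We put $Z=(\eta,\psi)$ and abbreviate the equations as $Z_t=\cF(Z)-(0,P)$. The mean of $\eta$ is conserved, and we take it to be zero. The field $V$ is the horizontal velocity at the surface, and we call its integral curves \emph{particles}. The \emph{Taylor coefficient} is $a=1+B_t+V\cdot\nabla B$.

We are concerned with the \emph{local exact controllability problem}:
\begin{quote}\itshape
for two small states $Z_0$, $Z_1$ of finite regularity, find a pressure $P$ supported in $\cO$ for which the solution of \eqref{WW} satisfies $Z(\cdot,T)=Z_1$.
\end{quote}

\begin{definition}
Let $m\ge\ell_0$ be an integer and $\eps>0$. System \eqref{WW} is $(m,\eps)$-controllable from $\cO$ if there are $\sigma\ge m$ and $\delta>0$ with the following property. For all $Z_0,Z_1\in H^\sigma_0\times H^\sigma$ of norm at most $\delta$, there are a pressure $P$ with compact support in $\cO$ and a solution $Z$ of \eqref{WW} such that
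\[
Z(\cdot,T)=Z_1,\qquad \|Z\|_{C^2([0,T];H^m)}+\|P\|_{C^1([0,T];H^m)}\le\eps .
\]
\end{definition}

This problem models a pneumatic wave maker. In the presence of surface tension it was solved by Alazard, Baldi and Han-Kwan \cite{ABH} for $d=1$, and by Zhu \cite{Zhu} in any dimension under the geometric control condition. See \cite{HP} for bottom topography and constant vorticity, and \cite{WY} for hydroelastic waves. These results hold in arbitrarily short time, because short waves travel fast. For pure gravity waves the situation is reversed: the group velocity at frequency $k$ is of order $|k|^{-1/2}$. In this case, linear models with a wall control were studied in \cite{RR,STW}. For the nonlinear equations, Alazard proved observability for low and medium frequencies \cite{A1} and energy decay estimates for sufficiently regular solutions with an absorbing zone \cite{A2}. We know of no published result on the exact controllability of \eqref{WW} in Sobolev spaces.

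Our starting point is the work of Chaves-Silva and Souza \cite{CS} on equations of Sobolev--Galpern type. There, high frequencies stay on vertical characteristics; this rules out fixed controls, and controllability is recovered by moving the control across the domain (see also \cite{CRZ,RZ}). For \eqref{WW}, the particles play the role of these characteristics. We first prove the following negative results.

\begin{theorem}\label{T:prop}
Let $Z\in C^2([0,T];H^{\ell_0})$ solve \eqref{WW}, with $\eta>-b$ and $a>0$ on $\overline Q$ and with $Z_0\in C^\infty$. If a particle $X(t)$, $0\le t\le T$, does not meet the support of $P$, then $Z(\cdot,T)$ is $C^\infty$ near $X(T)$.
\end{theorem}

\begin{theorem}\label{T:neg}
There is $c=c(d,b)>0$ with the following property. If $\eps\le c$ and some point of $\T^d$ is at distance greater than $\eps T/c$ from the projection of $\cO$ on $\T^d$, then \eqref{WW} is not $(m,\eps)$-controllable from $\cO$, for any $m\ge\ell_0$.
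\end{theorem}

Thus controllability for every $\eps$ requires the projection of $\cO$ to be dense. Our first positive result shows that this is essentially sharp.

\begin{theorem}\label{T:mov}
Let $T>0$ and suppose that the projection of $\cO$ is the whole of $\T^d$. Then \eqref{WW} is $(m,\eps)$-controllable from $\cO$ for all $m\ge\ell_0$ and $\eps>0$.
\end{theorem}

What matters is the motion of the control \emph{relative to the fluid}. So we may keep the control region fixed and move the fluid instead. This gives our main result.

\begin{theorem}\label{T:fix}
Let $\omega\subset\T^d$ be any nonempty open set, $m\ge\ell_0$ and $\eps>0$. There is $T>0$ such that \eqref{WW} is $(m,\eps)$-controllable from $\omega\times(0,T)$.
\end{theorem}

In both positive theorems, $Z$ and $P$ are $C^\infty$ in $x$ whenever $Z_0$ and $Z_1$ are. Theorem \ref{T:fix} needs no geometric condition. By Theorem \ref{T:neg}, if $\omega$ is not dense then the time must be at least of order $1/\eps$. We do not determine the optimal time, and our method loses derivatives, so that $\sigma>m$.

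Theorem \ref{T:fix} is an instance of Coron's return method \cite{Cbook}, which was applied to a water tank in \cite{Ctank} and to a vanishing characteristic speed in \cite{CGW}. Quasi-static deformations appear in \cite{Ctank,CT}, and they were combined with a Nash--Moser scheme in \cite{BC}. Our way of displacing particles is related to swimming in a perfect fluid \cite{CM} and to Lagrangian controllability \cite{GH}. We use the linearization of Lannes \cite{La} and the iteration of Moser \cite{Mo}. The proof of Theorem \ref{T:prop} is in the spirit of Bony \cite{Bo}. In place of the Carleman estimates of \cite{CS}, we construct the controls directly, with a cut-off function transported by the fluid.

\section{Negative Controllability Results}\label{S:neg}

\subsection{The linearized system}
We begin with the tools that are used in the whole paper. Given $R_0>0$ and $0<b_0<b$, let
\[
\fB=\{\eta\in H^r:\ \|\eta\|_{H^r}<R_0,\ \min\eta>-b_0\}.
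\]
Let $G(\eta)^{-1}$ be the inverse of $G(\eta)$ on functions with zero mean, extended by $0$ on constants, and let $G_0=G(0)=|D_x|\tanh(b|D_x|)$. We call a map \emph{regular} if it is $C^\infty$ and each of its derivatives is bounded on bounded sets.

\begin{lemma}\label{L:DN}
\begin{enumerate}
\item[(i)] For $\eta\in\fB$ and $\theta\in H^r$, the operators
\[
G(\eta):H^\sigma\to H^{\sigma-1}\ \ (\tfrac12\le\sigma\le\tfrac32),\quad G(\eta)^{-1}:H^{-1/2}\to H^{1/2},\quad [G(\eta),\theta]:H^{1/2}\to H^{1/2}
\]
are regular functions of $(\eta,\theta)$. The operator $G(\eta)$ is symmetric, vanishes on constants, and is uniformly coercive on $H_0^{1/2}$.
\item[(ii)] $dG(\eta)[h]\psi=-G(\eta)(hB)-\dv(hV)$.
\item[(iii)] Let $U$ be an open set that contains the $\delta$-neighborhood of an open set $U'$, and let $n\ge2r+1$. Then $\cF$ is regular from $(\fB\times H^r)\cap H^n(U)$ into $H^{n-r-1}(U')$, with bounds that depend on $U,U'$ only through $\delta$.
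\item[(iv)] If a distribution $u$ and $G_0u$ both vanish on a nonempty open set, then $u=0$.
\end{enumerate}
\end{lemma}

For a parameter $N\ge1$, $\sigma\in\R$ and $s\ge0$, we define
\[
|u|_{\sigma,s}^2=\sum_k\langle k\rangle^{2\sigma}\langle k/N\rangle^{2s}|\hat u_k|^2,\qquad
\|(\zeta,\varphi)\|_{\sigma,s}^2=|\zeta|^2_{\sigma,s}+|\varphi|^2_{\sigma+1/2,s},
\]
and we denote by $\cH_{\sigma,s}$ the space defined by the second norm. Let $\Pi_N$ be the projection on the frequencies $|k|\le N$. \emph{Constants never depend on $N$.} For $\sigma\ge r$, $|\cdot|_{\sigma,s}$ is an algebra norm. For an integer $j\ge0$, the bounds $|u|_{j,s}\le C_s$ for all $s$ are equivalent to $\|\partial^\alpha u\|_{L^2}\le C_\alpha N^{(|\alpha|-j)_+}$ for all $\alpha$.

\begin{lemma}\label{L:tr}
\begin{enumerate}
\item[(i)] Let $u\mapsto\cA(u)$ be a regular map from $\fB\times(H^r)^p$ into the bounded operators $H^\sigma\to H^{\sigma'}$, which commutes with translations. Let $j\ge0$ be an integer. If $|u|_{r+j,s}\le C_s$ for all $s$, then $|\cA(u)v|_{\sigma'+j,s}\le C_s'|v|_{\sigma+j,s}$ for all $s$.
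\item[(ii)] Let $\eta\in\fB$, and $|\eta|_{\ell,s}+|\theta|_{r,s}\le C_s$ for all $s$. If $v$ vanishes on the $\delta$-neighborhood of $\supp\theta$ and $N\ge N_0(\delta,b)$, then $|\theta G(\eta)v|_{1/2,s}\le C_s'N^{d+2}\|v\|_{H^{1/2}}$.
\end{enumerate}
\end{lemma}

Both lemmas are proved in Appendix \ref{A:DN}. Lemma \ref{L:tr}(i) applies to multiplication operators, to the operators of Lemma \ref{L:DN}(i), and to their derivatives in $\eta$. If $\cA$ is linear in one of its arguments, a small factor in the bounds for that argument carries over to the conclusion. The same proof shows that $\cF$ is regular from $H^{r+j}$ into $H^j$ for $j\ge r$, as long as $\eta\in\fB$.

Let now $Z=(\eta,\psi)$ be any function of $(x,t)$, not necessarily a solution. Put $G=G(\eta)$, $D=\partial_t+V\cdot\nabla$ and, for $U=(\zeta,\varphi)$,
\[
\cL U=\big(\zeta_t+\dv(V\zeta)-G\varphi,\ D\varphi+a\zeta\big).
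\]
For a variation $\dot Z=(\dot\eta,\dot\psi)$, let $U=(\dot\eta,\dot\psi-B\dot\eta)$. By Lemma \ref{L:DN}(ii), the variation of $G(\eta)\psi$ is $G\varphi-\dv(V\zeta)$. The variation of $\cQ$ is $V\cdot\nabla\dot\psi-BV\cdot\nabla\zeta-B\,(G\varphi-\dv(V\zeta))$. Therefore, as in \cite{La},
\begin{equation}\label{good}
\dot Z_t-d\cF(Z)\dot Z=(h_1,h_2)\quad\Longleftrightarrow\quad \cL U=(h_1,h_2-Bh_1).
\end{equation}

We need estimates for $\cL$ that stay uniform for slow motions on long time intervals.

\begin{assumption}\label{H}
We have $0<\mu\le1$, $N\ge\mu^{-4}$, and a function $\kappa:[0,T]\to(0,\mu]$ with $\int_0^T\kappa\,dt\le C$. The function $Z$ is $C^2$ in time, $\eta(t)\in\fB$, $a\ge1/C$, and for all $s$ and $t$,
\[
\mu|\eta|_{\ell,s}+|\eta_t|_{\ell,s}+|\eta_{tt}|_{\ell,s}+|\psi|_{\ell,s}+|\psi_t|_{\ell,s}+|\psi_{tt}|_{\ell,s}\le C_s\kappa(t).
\]
\end{assumption}

Constants derived from this assumption depend on $\fB$, $C$ and $(C_s)$, but not on $\mu$, $N$ or $T$. Since $(B,V)$ is linear in $\psi$, Lemma \ref{L:tr}(i) gives
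\begin{equation}\label{coef}
|\partial_t^j(B,V)|_{2r+1,s}\le C_s\kappa\quad(j\le2),\qquad |a-1|_{2r,s}+|a_t|_{2r,s}\le C_s\kappa .
\end{equation}

\begin{lemma}\label{L:en}
Suppose that Assumption \ref{H} holds.
\begin{enumerate}
\item[(i)] For $0\le\sigma\le1$ and $s\ge0$, the Cauchy problem for $\cL U=F$ is well posed in $\cH_{\sigma,s}$, forward and backward in time. If $\bar\zeta$ is the mean of $\zeta$ and $I$ is the interval between $t_0$ and $t$, then
\[
\|U(t)\|_{\sigma,s}\le C_s\mu^{-2\sigma}\Big(\|U(t_0)\|_{\sigma,s}+\int_I\big(\|F\|_{\sigma,s}+|\bar\zeta|\big)\,dt'\Big).
\]
\item[(ii)] Let $D\theta=q$. If $\|\partial^\alpha\theta(t_0)\|_{L^\infty}+\int_0^T\|\partial^\alpha q\|_{L^\infty}dt\le C_\alpha N^{(|\alpha|-r)_+}$ for all $\alpha$, then $\|\partial^\alpha\theta(t)\|_{L^\infty}\le C'_\alpha N^{(|\alpha|-r)_+}$ for all $\alpha$ and $t$.
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{A:en}. We shall use twice the identity
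\begin{equation}\label{cut}
\cL(\theta U)=\theta\cL U+(D\theta)U+([\theta,G]\varphi,0).
\end{equation}
Its last term is half a derivative smoother than $U$. This is the precise sense in which high frequencies follow the particles.

\subsection{Gravity waves with controls that miss a particle}

\begin{proof}[Proof of Theorem \ref{T:prop}]
Let $\cT_\varrho(t)$ be the image of the ball $\{|x-X(0)|<\varrho\}$ by the flow of $V$. For small $\varrho$, $P(t)$ vanishes on $\cT_\varrho(t)$ for all $t$. Suppose that $n\ge\ell_0$ is an integer and that $\sup_t\|Z(t)\|_{H^n(\cT_\varrho(t))}<\infty$. We prove the same with $n+1$ in place of $n$ and any $\varrho'<\varrho$ in place of $\varrho$. The theorem then follows by induction.

Fix $\varrho>\varrho_1>\dots>\varrho_4>\varrho'$. All the estimates below are uniform in $t$ and in $N$ large. Let $Z_N=S(D_x/N)Z$, where $S$ is smooth, even, supported in the unit ball and equal to $1$ near $0$. Put $R=Z-Z_N$ and $j=r+5$. Since the kernel of $S(D_x/N)$ decays rapidly,
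\[
\|R\|_{H^r}+\|R\|_{H^{n-j}(\cT_{\varrho_1})}\le CN^{-j}.
\]
The function $Z_N$ satisfies Assumption \ref{H} with $\mu=\kappa=1$. In the rest of this proof, $\cL$, $G$, $B$ and $D$ refer to $Z_N$. We have
\[
R_t-d\cF(Z_N)R=h:=E_N-H_N-(0,P),
\]
where $H_N=\partial_tZ_N-\cF(Z_N)$ and $E_N=\cF(Z)-\cF(Z_N)-d\cF(Z_N)R$. The function $h$ is bounded in $H^2$, and $|H_N|_{1,s}\le C_s$ for all $s$. By Taylor's formula and Lemma \ref{L:DN}(iii),
\[
\|E_N\|_{H^{n-j-r-1}(\cT_{\varrho_2})}\le CN^{-2j}.
\]

Let $\chi(\cdot,t)$ be supported in $\cT_{\varrho_2}(t)$ and equal to $1$ on $\cT_{\varrho_3}(t)$, with bounded $x$-derivatives. Put $h''=(1-\Pi_N)(\chi E_N)$ and $h'=h-h''$. Then
\[
\|h''\|_{H^1}\le CN^{-(n-j-r-2)-2j}=CN^{-n-3},\qquad h'=\Pi_N(\chi E_N)-H_N\ \text{ on }\cT_{\varrho_3}.
\]
Write $R=R'+R''$, where $R''$ solves the linearized equation with source $h''$ and $R''(0)=0$. By \eqref{good} and Lemma \ref{L:en}, $\|R''\|_{L^2}\le CN^{-n-3}$. Let $U'=(\zeta',\varphi')$ correspond to $R'$ as in \eqref{good}. It is bounded in $\cH_{1,0}$. Since $Z_0$ is smooth, $U'(0)$ is bounded in every $\cH_{1/2,s}$.

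\begin{claim}\label{C1}
Let $\chi'(\cdot,t)$ be supported in $\cT_{\varrho_4}(t)$, with bounded $x$-derivatives. Then $\|\chi'U'\|_{0,s}\le C_sN^{d+2}$ for every integer $s$.
\end{claim}

\begin{proof}[Proof of Claim \ref{C1}]
Take smooth functions $\theta_0,\dots,\theta_{2s}$, compactly supported in $\cT_{\varrho_3}(0)$ and equal to $1$ near $\overline{\cT_{\varrho_4}(0)}$, with $\theta_i=1$ near $\supp\theta_{i+1}$. Extend them in time by $D\theta_i=0$. The velocity of $Z_N$ converges to $V$ in $C^1$. So for $N$ large the same inclusions hold at all times, with uniform margins. By Lemma \ref{L:en}(ii), the $\theta_i$ are bounded in every norm $|\cdot|_{r,s'}$. We have
\[
[\theta_{i+1},G]\varphi'=[\theta_{i+1},G](\theta_i\varphi')+\theta_{i+1}G\big((1-\theta_i)\varphi'\big),
\]
and these two terms are estimated by parts (i) and (ii) of Lemma \ref{L:tr}. Moreover $\theta_{i+1}\cL U'$ is bounded in every $\cH_{1/2,s'}$, by the formula for $h'$ on $\cT_{\varrho_3}$. Hence \eqref{cut} and Lemma \ref{L:en}(i) give
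\[
\|\theta_{i+1}U'\|_{0,(i+1)/2}\le\|\theta_{i+1}U'\|_{1/2,i/2}\le C\Big(N^{d+2}+\sup_t\|\theta_iU'\|_{0,i/2}\Big).
\]
We iterate from $i=0$ and use $\chi'=\chi'\theta_{2s}$.
\end{proof}

Choose $\chi'=1$ on $\cT_{\varrho'}$. Then $\chi'Z=\chi'(Z_N+R')+\chi'R''$, and the first term is $O(N^{d+2})$ in every norm $|\cdot|_{0,s}$. With $M=N^{(n+3)/(n+2)}$ and $s$ large, we obtain
\[
\|(1-\Pi_M)(\chi'Z)\|_{L^2}\le C_sN^{d+2}(N/M)^s+CN^{-n-3}\le CM^{-n-2}.
\]
This holds for all large $M$, so $\chi'Z$ is bounded in $H^{n+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:neg}]
If $c$ is small, a solution with $\|Z\|_{C^2([0,T];H^m)}\le\eps\le c$ satisfies $\eta>-b$, $a\ge1/2$ and $|V|\le\eps/c$. The particle issued from the given point then does not meet $\cO$. By Theorem \ref{T:prop}, every state reached from $Z_0=0$ is $C^\infty$ on some open set. But every ball of $H^\sigma_0\times H^\sigma$ contains states that are nowhere $C^\infty$.
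\end{proof}

\section{Positive Controllability Results}\label{S:pos}

Theorems \ref{T:mov} and \ref{T:fix} rest on the same two propositions. For a state $Y$, a control $f$, and a triple $h=(H,Z_0,Z_1)$ formed by a source and two end values, we put
\[
\tn{Y}_{\sigma,s}=\sup_t\sum_{j\le2}|\partial_t^jY|_{\sigma,s},\qquad
\tn{f}_{\sigma,s}=\sup_t\sum_{j\le1}|\partial_t^jf|_{\sigma,s},
\]
\[
\tn{h}_{\sigma,s}=\sup_t\sum_{j\le1}|\partial_t^jH|_{\sigma,s}+|Z_0|_{\sigma,s}+|Z_1|_{\sigma,s}.
\]
The norm of a pair $(Y,f)$ is the sum of the two norms. We omit the index $s$ when $s=0$; these norms do not depend on $N$. The first components of $Y$, $H$, $Z_0$, $Z_1$, and of the final states $W$ below, always have zero mean.

Let $Z$ satisfy Assumption \ref{H} and let $\chi\in C_c^\infty(Q)$. We denote by $\cR p$ the value at time $T$ of the solution of $\cL U=(0,p)$, $U(0)=0$. We consider two conditions. The first says that every particle visits the control region, and the second that low frequencies can be approximately controlled.
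\begin{enumerate}
\item[(S1)] There are $T_1\le\min(T,C/\mu)$ and $q\in C_c^\infty(\T^d\times(0,T_1))$ such that $q\ge0$, $\chi=1$ on $\supp q$, $|\partial_{x,t}^\alpha q|\le C_\alpha\mu$, and $\int_0^Tq(X(t),t)\,dt\ge1/C$ for every particle $X$.
\item[(S2)] There is a linear map $W\mapsto p_2[W]\in C_c^\infty(Q)$ such that $\chi p_2=p_2$, $\tn{p_2[W]}_{0,s}\le C_s\|W\|_{0,s}$, and $K_2W:=W-\cR p_2[W]$ satisfies
\[
\|K_2W\|_{0,0}\le\eps_*\mu^2\|W\|_{1/2,0},\qquad \|K_2W\|_{1/2,s}\le C_s\|W\|_{1/2,s}.
\]
\end{enumerate}

\begin{proposition}\label{P:lin}
There is an integer $\nu=\nu(d)\ge r$ with the following property. Suppose that Assumption \ref{H}, {\rm(S1)} and {\rm(S2)} hold, that $T\le N$, and that $\eps_*$ is small enough in terms of the constants in Assumption \ref{H} and {\rm(S1)}. Then, for every $h=(H,Z_0,Z_1)$ whose norms are all finite, there is $(\dot Z,p)$ such that $\chi p=p$,
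\[
\dot Z_t-d\cF(Z)\dot Z-(0,p)=H,\qquad \dot Z(0)=Z_0,\qquad \dot Z(T)=Z_1,
\]
and
\begin{equation}\label{right}
\tn{(\dot Z,p)}_{0,s}\le C_sN^\nu\tn{h}_{0,s+\nu}\qquad\text{for all }s\ge0 .
\end{equation}
\end{proposition}

\begin{proof}
First, we control the high frequencies. Define $\vartheta_1$ and $\vartheta_2$ by
\[
D\vartheta_1=q,\quad\vartheta_1(0)=0,\qquad D\vartheta_2=0,\quad\vartheta_2(T)=\vartheta_1(T).
\]
By (S1), $\vartheta_2\ge1/C$. The function $\theta=\vartheta_1/\vartheta_2$ vanishes near $t=0$ and equals $1$ for $t\ge T_1$, and $\vartheta:=D\theta=q/\vartheta_2$ is supported in $\supp q$. By Lemma \ref{L:en}(ii), $|\theta|_{r,s}+|\vartheta|_{r,s}\le C_s$.

Given a smooth $W$, let $U=(\zeta,\varphi)$ solve $\cL U=0$, $U(T)=W$. Then $\zeta$ has zero mean and $\|U\|_{0,s}\le C_s\|W\|_{0,s}$. Set
\[
\widetilde U=\big(\theta\zeta,\ \theta\varphi+\vartheta G^{-1}\zeta\big),
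\]
so that $\widetilde U(0)=0$ and $\widetilde U(T)=W$. The term $\vartheta G^{-1}\zeta$ is there to cancel the first component of $(D\theta)U$ in \eqref{cut}. Indeed, $\cL\widetilde U=(e,p_1[W])$ with
\[
e=[\theta,G]\varphi+[\vartheta,G]G^{-1}\zeta,\qquad p_1[W]=\vartheta\varphi+D(\vartheta G^{-1}\zeta).
\]
The control $p_1[W]$ is supported in $\supp q$. The error $e$ vanishes for $t\ge T_1$, and $|e|_{1/2,s}\le C_s\|W\|_{0,s}$ by Lemma \ref{L:tr}(i).

The state $K_1W:=W-\cR p_1[W]$ is the final value of the solution with source $(e,0)$ and zero initial value. The first component of that solution has the same mean as $\theta\zeta$, and this mean vanishes for $t\ge T_1$. So Lemma \ref{L:en}(i) gives
\begin{equation}\label{K1}
\|K_1W\|_{1/2,s}\le C_s\mu^{-1}T_1\|W\|_{0,s}\le C_s\mu^{-2}\|W\|_{0,s}.
\end{equation}

Next, we remove the error. We have $\cR(p_1[W]+p_2[K_1W])=W-KW$, where $K=K_2K_1$. By \eqref{K1}, (S2) and $\mu^{-2}\le N^{1/2}$, if $\eps_*$ is small then
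\[
\|KW\|_{0,0}\le\tfrac12\|W\|_{0,0},\qquad \|KW\|_{1/2,s}\le C_s'N^{1/2}\|W\|_{0,s}.
\]
Splitting the frequencies at $|k|=4(C_s')^2N$, we deduce
\[
\|KW\|_{0,s}\le\tfrac12\|W\|_{0,s}+C_s\|W\|_{0,0}.
\]
It follows that the Neumann series for $(1-K)^{-1}$ converges on $\cH_{0,0}$ and that its partial sums are bounded on each $\cH_{0,s}$. Hence $\|(1-K)^{-1}W\|_{0,s}\le C_s\|W\|_{0,s}$.

Finally, we write the problem in the form \eqref{good}. We solve it with $p=0$ from the prescribed initial value, and call $W_*$ the difference between the prescribed final value and the one obtained. With $W=(1-K)^{-1}W_*$, the control $p=p_1[W]+p_2[K_1W]$ solves the problem.

It remains to check \eqref{right}. Time derivatives of solutions of $\cL U=F$, up to order two, and of $\vartheta_2$ are read off from their equations. Thus $\dot Z,\dot Z_t,\dot Z_{tt},p,p_t$ are obtained from $h$ by a fixed number of operations of the following kinds:
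\begin{itemize}
\item solving a Cauchy problem for $\cL$, or applying $(1-K)^{-1}$, $K_1$, $p_2$ or $\partial_tp_2$;
\item applying $\nabla$, or $G$, $G^{-1}$ and their first two time derivatives;
\item multiplying by $a$, $a_t$, or by $B$, $V$, $\vartheta$ and their first two time derivatives.
\end{itemize}
We have $T,\mu^{-1}\le N$ and $\langle k\rangle\le N\langle k/N\rangle$. So by Lemmas \ref{L:tr} and \ref{L:en} and by \eqref{coef}, each operation is bounded from $|\cdot|_{0,s+c}$ to $|\cdot|_{0,s}$ with norm at most $C_sN^c$, where $c$ depends only on $d$. This proves \eqref{right}.
\end{proof}

The second proposition turns an approximate trajectory into an exact one. It is proved in Appendix \ref{A:N}.

\begin{proposition}\label{P:N}
Let $m\ge\ell_0+\nu$. There are integers $\beta$ and $\sigma$, depending only on $m$ and $d$, with the following property. Suppose that for each small $\rho>0$ we have a time $T$ and functions $Z^\rho$, $P^\rho$, $\chi$, bounded in every $C^k(\overline Q)$ uniformly in $\rho$, such that:
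\begin{enumerate}
\item[(a)] $\eta^\rho$ has zero mean, $Z^\rho(0)=Z^\rho(T)=0$, and $\|Z^\rho_t-\cF(Z^\rho)+(0,P^\rho)\|_{C^1([0,T];H^\nu)}=o(\rho^\beta)$;
\item[(b)] whenever $N\ge1/\rho$, $Y=\Pi_NY$ and $\tn{Y}_\ell\le\rho$, the function $Z=Z^\rho+Y$ satisfies the hypotheses of Proposition \ref{P:lin}, with constants independent of $\rho$, $N$ and $Y$.
\end{enumerate}
Then for each small enough $\rho$ there is $\delta>0$ such that any $Z_0,Z_1\in H_0^\sigma\times H^\sigma$ of norm at most $\delta$ are joined by a solution $Z^\rho+Y$ of \eqref{WW} with pressure $P^\rho-\chi f$, where $\tn{(Y,f)}_m\le\rho$. If $Z_0$ and $Z_1$ are smooth, then $\tn{(Y,f)}_{m'}<\infty$ for all $m'$.
\end{proposition}

In the proofs of the two theorems we may increase $m$ and decrease $\eps$. So we assume that $m\ge\ell_0+\nu$ and that the ball of radius $\eps$ in $H^m$ lies in a fixed set $\fB$.

To verify (S2), we compare $\cL$ with the operator $\cL_0$ associated with $Z=0$. By \eqref{coef} and Lemma \ref{L:tr}(i),
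\begin{equation}\label{pert}
\|(\cL-\cL_0)U\|_{1/2,s}\le C_s\frac{\kappa(t)}{\mu}\|U\|_{3/2,s}.
\end{equation}
Let $\Omega=G_0^{1/2}$. When $\zeta$ has zero mean, we identify $U$ with $v=\varphi+i\Omega^{-1}\zeta$. This is a complex function with real mean, and $|v|_{\sigma+1/2,s}$ is equivalent to $\|U\|_{\sigma,s}$. The equation $\cL_0U=(0,p)$ becomes
\begin{equation}\label{flat}
v_t=i\Omega v+p .
\end{equation}

\subsection{Gravity waves with moving controls}

\begin{proof}[Proof of Theorem \ref{T:mov}]
By compactness there is $q\in C_c^\infty(\cO)$, $q\ge0$, with $\int_0^Tq(x,t)\,dt>0$ for every $x$. Let $\chi\in C_c^\infty(\cO)$ equal $1$ on $\supp q$, and take $Z^\rho=0$ and $P^\rho=0$. For $Y$ as in Proposition \ref{P:N}(b), Assumption \ref{H} holds with $\mu=1$ and $\kappa=\rho$. Since $V=O(\rho)$, (S1) holds for small $\rho$, with $T_1=T$. This fixes $\eps_*$.

We claim that the states of \eqref{flat} reached from $0$ by real controls in $C_c^\infty(\{q>0\})$ are dense among the $H^{1/2}$ functions with real mean. Otherwise there is a nonzero $w_T\in H^{-1/2}$, with real mean, such that the real part $u$ of $w=e^{i(t-T)\Omega}w_T$ vanishes on $\{q>0\}$. Since $u_{tt}=-G_0u$, $G_0u$ vanishes there too. By Lemma \ref{L:DN}(iv), $u=0$ on $\T^d\times I$ for some interval $I$. There $\Omega\operatorname{Im}w=-u_t=0$, so $w=0$, a contradiction.

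Choose $\Lambda$ so large that $\|(1-\Pi_\Lambda)W\|_{0,0}\le\frac13\eps_*\|W\|_{1/2,0}$. Approximating each element of a basis of the range of $\Pi_\Lambda$, we get a linear map $p_2$ of finite rank, with values in $C_c^\infty(\{q>0\})$, such that the solution $U^0$ of $\cL_0U^0=(0,p_2[W])$, $U^0(0)=0$, satisfies
\[
\|U^0(T)-\Pi_\Lambda W\|_{0,0}\le\tfrac13\eps_*\|W\|_{0,0}.
\]
This map does not depend on $\rho$. By \eqref{pert} and Lemma \ref{L:en}, $\|\cR p_2[W]-U^0(T)\|_{0,0}\le C\rho\|W\|_{0,0}$. So the bound involving $\eps_*$ in (S2) holds for small $\rho$. The other bounds hold because $p_2$ has finite rank and smooth values. Proposition \ref{P:N} now gives the theorem.
\end{proof}

\subsection{Gravity waves with fixed controls}

Fix $\chi_0\in C_c^\infty(\omega)$ with $\chi_0\ge0$ and $\int\chi_0=1$, and let $\omega_0=\{\chi_0>0\}$. For a function $h$ with zero mean, let $V_h(\eta)$ be the velocity $V$ associated with the state $(\eta,G(\eta)^{-1}h)$. It is the horizontal velocity of the surface particles when the surface $\eta$ is deformed at the rate $h$. The next lemma says that small deformations inside $\omega_0$ can bring every particle into $\omega_0$.

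\begin{lemma}\label{L:paddle}
There are $L>0$ and $\eta_0\in C_c^\infty(\omega_0\times(0,L))$, with zero mean in $x$ and $\sup_\tau\|\eta_0(\tau)\|_{H^m}\le\eps/4$, such that every integral curve of $V^0=V_{\partial_\tau\eta_0}(\eta_0)$ on $[0,L]$ meets $\omega_0$.
\end{lemma}

\begin{proof}
Take small concentric open balls $\omega_2\Subset\omega_1\Subset\omega_0$, and let $\mathcal D$ be the space of functions in $C_c^\infty(\omega_2)$ with zero mean. For $h,k\in\mathcal D$, define the vector field
\[
J(h,k)=dV_k(0)[h]-dV_h(0)[k]+(V_h(0)\cdot\nabla)V_k(0)-(V_k(0)\cdot\nabla)V_h(0).
\]

\begin{claim}\label{C2}
For each $x\notin\overline{\omega_2}$, the vectors $J(h,k)(x)$ span $\R^d$.
\end{claim}

\begin{proof}[Proof of Claim \ref{C2}]
Let $\psi_k=G_0^{-1}k$. At $\eta=0$ we have $B=k$ and $V_k=\nabla\psi_k$. By Lemma \ref{L:DN}(ii),
\[
dV_k(0)[h]=\nabla(hk)+\nabla G_0^{-1}\dv(h\nabla\psi_k)-k\nabla h .
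\]
So, outside $\overline{\omega_2}$,
\[
J(h,k)=\nabla G_0^{-1}\dv(h\nabla\psi_k-k\nabla\psi_h)+(\nabla\psi_h\cdot\nabla)\nabla\psi_k-(\nabla\psi_k\cdot\nabla)\nabla\psi_h .
\]
The convolution kernel $\Gamma$ of the pseudodifferential operator $G_0^{-1}$ is smooth away from $0$. Take a real $f\in C_c^\infty(\omega_2)$, an index $j$ and a large integer $\lambda$, and define $h,k\in\mathcal D$ by
\[
h+ik=(i\lambda)^{-1}\partial_j(fe^{i\lambda x_j}).
\]
As $\lambda\to\infty$, $\psi_h$ and $\psi_k$ tend to $0$ with all their derivatives near $x$. Moreover, in $L^2$,
\[
h+ik=fe^{i\lambda x_j}+o(1),\qquad \nabla\psi_h+i\nabla\psi_k=ie_jfe^{i\lambda x_j}+o(1).
\]
Hence $h\nabla\psi_k-k\nabla\psi_h\to f^2e_j$ in $L^1$, and
\[
J(h,k)(x)\longrightarrow\int\nabla\partial_j\Gamma(x-y)f(y)^2\,dy .
\]
Suppose that $\xi\in\R^d$ is orthogonal to all the $J(h,k)(x)$. Then $u=\xi\cdot\nabla\partial_j\Gamma$ vanishes on the open set $x-\omega_2$, which does not contain $0$. So does $G_0u=\xi\cdot\nabla\partial_j\delta_0$. By Lemma \ref{L:DN}(iv), $u=0$. Thus $\xi\cdot\nabla\partial_j\delta_0=0$, that is, $\xi=0$.
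\end{proof}

By compactness, there are $h_1,\dots,h_M\in\mathcal D$ such that the $J(h_i,h_j)(x)$ span $\R^d$ at every $x\in\T^d\setminus\omega_1$. Let $\mathcal U$ be a ball around $0$ in $\R^M$ on which $\eta_\alpha=\sum\alpha_ih_i$ satisfies $\|\eta_\alpha\|_{H^m}\le\eps/4$. On $\T^d\times\mathcal U$, consider the smooth vector fields
\[
X_i=V_{h_i}(\eta_\alpha)(x)\cdot\nabla_x+\partial_{\alpha_i}.
\]
At $\alpha=0$ we have $[X_i,X_j]=J(h_i,h_j)\cdot\nabla_x$. So the $X_i$ and their brackets span the tangent space at each point $(x,0)$ with $x\notin\omega_1$. By the Chow--Rashevskii theorem (see \cite[Chapter 3]{Cbook}), each such point can be joined to all nearby points by concatenating integral curves of the fields $\pm X_i$. The set $\T^d\setminus\omega_1$ is connected and contains points of $\omega_0$. Hence every $(x,0)$ can be joined in this way to a point of $\omega_0\times\{0\}$.

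Reparametrize such a curve smoothly, so that it is stationary near its corners and its ends, and let $\alpha(\tau)$ be its second component. Since $V_h$ is linear in $h$, the flow of $V_{\partial_\tau\eta_\alpha}(\eta_\alpha)$ carries $x$, and hence a neighborhood of $x$, into $\omega_0$. Running $\alpha(\tau)$ backward then returns every point to its initial position. Finitely many of these neighborhoods cover $\T^d$, and we concatenate the corresponding round trips.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:fix}]
For small $\mu>0$, we set
\[
T_1=L/\mu,\qquad \Lambda=\mu^{-6},\qquad T=\mu^{-18},\qquad \rho=\mu^{35}.
\]
On $[0,T_1]$ we perform the deformation of Lemma \ref{L:paddle} slowly. On $[T_1,T]$ the reference state is at rest.

\smallskip\noindent\emph{The approximate trajectory.}
Let $\tau=\mu t$. For a function $\eta(x,\tau)$ with zero mean, put
\[
\Psi(\eta)=G(\eta)^{-1}\partial_\tau\eta,\qquad I(\eta)=\partial_\tau\Psi(\eta)+\cQ(\eta,\Psi(\eta)).
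\]
Define $\eta^{(0)}=\eta_0$ and
\[
\eta^{(n+1)}=\eta_0-\mu^2\Big(I(\eta^{(n)})-\chi_0\int_{\T^d}I(\eta^{(n)})\,dx\Big).
\]
The map $I$ is local in $\tau$, vanishes at $0$, and is Lipschitz on bounded sets from $C^{k+c}$ to $C^k$, for every $k$ and a fixed $c$. By induction, $\eta^{(n)}$ has zero mean and the same support in $\tau$ as $\eta_0$, or a smaller one, and $\eta^{(n+1)}-\eta^{(n)}=O(\mu^{2n+2})$ in every $C^k$. Take $n=18\beta$ and
\[
Z^\rho=\big(\eta^{(n)},\mu\Psi(\eta^{(n)})\big),\qquad P^\rho=-\eta_0-\mu^2\chi_0\int_{\T^d}I(\eta^{(n)})\,dx,
\]
evaluated at $\tau=\mu t$ and extended by $0$ for $t\ge T_1$. The pressure $P^\rho$ has compact support in $\omega\times(0,T)$. Since $\cQ$ is quadratic in $\psi$,
\[
Z^\rho_t-\cF(Z^\rho)+(0,P^\rho)=\big(0,\eta^{(n)}-\eta^{(n+1)}\big)=O(\mu^{36\beta+2})=o(\rho^\beta).
\]
This is hypothesis (a) of Proposition \ref{P:N}.

\smallskip\noindent\emph{Assumption \ref{H} and condition {\rm(S1)}.}
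Let $N$ and $Y$ be as in hypothesis (b). Then $T\le N$, and Assumption \ref{H} holds for $Z^\rho+Y$ with $\kappa=\mu$ on $[0,T_1]$ and $\kappa=\rho$ on $(T_1,T]$. Let $q(x,t)=\mu\chi_0(x)g_0(\mu t)$, where $g_0\in C_c^\infty(0,L)$ is nonnegative and equals $1$ near the support in $\tau$ of $\eta_0$. By Lemma \ref{L:paddle} and compactness, the integral of $\chi_0g_0$ along the integral curves of $V^0$ has a positive lower bound. On $[0,T_1]$ we have $V/\mu=V^0+O(\mu^2)$ in $C^1_x$. In the time $\tau$, the particles are therefore uniformly close to those curves. So (S1) holds for small $\mu$. For $\chi$ we take a function in $C_c^\infty(\omega\times(0,T))$, with derivatives bounded uniformly in $\mu$, that equals $1$ on $\supp\chi_0\times[1,T-1]$.

\smallskip\noindent\emph{Condition {\rm(S2)}.}
For an integer $j\ge0$, let $E_j$ be the span of the $e^{ik\cdot x}$ with $|k|^2=j$, and let $\pi_j$ be the orthogonal projection on $E_j$. We use the inequality
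\begin{equation}\label{eig}
\int\chi_0|u|^2\,dx\ge c\int|u|^2\,dx\qquad\text{for all }u\in E_j,\ j\ge0,
\end{equation}
with $c>0$ independent of $j$. It follows from the observability of the Schr\"odinger equation on $\T^d$ from any nonempty open set \cite{AM}, applied to stationary states. Thus $\Gamma_j=\pi_j\chi_0\pi_j$ has a uniformly bounded inverse on $E_j$.

On $E_j$, $\Omega$ acts as the number $\Omega_j=(j\tanh^2(b\sqrt j))^{1/4}$. We have $\Omega_{j+1}^4-\Omega_j^4\ge\tanh^2b$, and so
\begin{equation}\label{gap}
|\Omega_{j'}-\Omega_j|\ge c\Lambda^{-3/2}\qquad\text{for }j\le\Lambda^2,\ j'\ne j .
\end{equation}
Let $g_1\in C_c^\infty(\frac12,1)$ have integral $1$. If $v$ is the complex function that corresponds to $W$, set
\[
p_2[W]=\chi_0(x)\,\frac{g_1(t/T)}{T}\sum_{j\le\Lambda^2}c_j\operatorname{Re}\big(e^{i\Omega_j(t-T)}\Gamma_j^{-1}\pi_jv\big),\qquad c_0=1,\quad c_j=2\ \ (j\ge1).
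\]
Since $\Lambda^{3/2}\le T$, we have $\tn{p_2[W]}_{0,s}\le C_s\|W\|_{0,s}$. Let $U^0$ solve $\cL_0U^0=(0,p_2[W])$, $U^0(0)=0$. By \eqref{flat}, its final value is $\int_0^Te^{i(T-t)\Omega}p_2\,dt$. We expand the real parts and project on each $E_{j'}$. The non-oscillating terms add up to $\sum_{j\le\Lambda^2}\pi_jv=\Pi_\Lambda v$. Every other term has a nonzero time frequency $\Omega_{j'}\pm\Omega_j$. By \eqref{gap} and one integration by parts, it carries a factor $O(\Lambda^{3/2}/T)$. Summing over $j$ with the Cauchy--Schwarz inequality, we find
\[
\|U^0(T)-\Pi_\Lambda W\|_{1/2,s}\le C_s\Lambda^{5/2}T^{-1}\|W\|_{1/2,s},\qquad
\sup_t\|U^0\|_{3/2,s}\le C_s\Lambda^2\|W\|_{1/2,s}.
\]
The function $U^0$ vanishes for $t\le T/2$, and $\kappa=\rho$ for $t\ge T/2$. So \eqref{pert} and Lemma \ref{L:en} give
\[
\|\cR p_2[W]-U^0(T)\|_{1/2,s}\le C_s\mu^{-2}\rho T\Lambda^2\|W\|_{1/2,s}.
\]
Also $\|(1-\Pi_\Lambda)W\|_{0,0}\le\Lambda^{-1/2}\|W\|_{1/2,0}$. Our choice of parameters makes
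\[
\Lambda^{-1/2}=\Lambda^{5/2}T^{-1}=\mu^{-2}\rho T\Lambda^2=\mu^3 .
\]
Hence (S2) holds with $\eps_*=C\mu$, which is as small as required when $\mu$ is small.

\smallskip
We now apply Proposition \ref{P:N} and fix $\mu$ small. The pressure $P^\rho-\chi f$ has compact support in $\omega\times(0,T)$. The norms of the solution and of the pressure add up to at most $2\sup_\tau\|\eta_0\|_{H^m}+O(\mu)\le\eps$.
\end{proof}

\begin{remark}
The controlled solution is the only one in $C^2([0,T];H^{\ell_0})$ with its initial value and pressure. Indeed, the difference $R$ of two solutions solves the linearized equation with a source of size $O(\|R\|_{H^{2r}}^2)=O(\|R\|_{L^2})$ in $H^r$. The basic estimate \eqref{basic} below needs only this finite regularity, and Gronwall's lemma gives $R=0$.
\end{remark}

\appendix

\section{Estimates for the Dirichlet--Neumann operator}\label{A:DN}

\begin{proof}[Proof of Lemma \ref{L:DN}]
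The facts in this lemma are classical; compare \cite{La}. Take $b_0<b_1<b$ and a smooth nondecreasing function $\varsigma(z)$, equal to $0$ for $z\le-b_1$ and to $1$ near $0$, with $\sup\varsigma'<1/b_0$. The map $(x,z)\mapsto(x,z+\varsigma(z)\eta(x))$ sends $S=\T^d\times(-b,0)$ onto the fluid domain. In these coordinates the potential solves
\[
\dv(\mathbf A\nabla\phi)=0\ \text{ in }S,\qquad\phi|_{z=0}=\psi,\qquad\text{and}\qquad G(\eta)\psi=e_z\cdot\mathbf A\nabla\phi|_{z=0},
\]
with the same condition at the bottom. In this appendix $\nabla$ and $\dv$ act on $(x,z)$ when applied to functions on $S$. The matrix $\mathbf A$ is symmetric, uniformly positive, equal to the identity for $z\le-b_1$, and a regular function of $\eta\in\fB$ with values in $C^2$.

Consider more generally $\dv(\mathbf A\nabla\phi)=\dv F+f$, with $F$ and $f$ supported in $z\ge-b_1$. The Lax--Milgram lemma and $H^2$ regularity give
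\[
\|\nabla\phi\|_{H^j(S)}\le C\big(\|\psi\|_{H^{j+1/2}}+\|F\|_{H^j(S)}+\|f\|_{L^2(S)}\big),\qquad j=0,1 .
\]
The derivatives of $\phi$ with respect to $\eta$ solve problems of the same form. So the solution operator is regular in $\eta$.

The assertion on $G(\eta)$ follows for $\sigma=\frac32$ from the trace theorem, and for $\sigma=\frac12$ from Green's formula $(G(\eta)\psi,\psi')=\int_S\mathbf A\nabla\phi\cdot\nabla\phi'$. The intermediate values follow by interpolation. Green's formula also gives symmetry and coercivity, and hence the assertion on $G(\eta)^{-1}$.

For the commutator, let $\tilde\theta=\varsigma(z)\theta(x)$, and let $w$ be the potential of $\theta\psi$ minus $\tilde\theta\phi$. Then $w|_{z=0}=0$ and
\[
\dv(\mathbf A\nabla w)=-2\mathbf A\nabla\tilde\theta\cdot\nabla\phi-\phi\dv(\mathbf A\nabla\tilde\theta).
\]
The right-hand side is bounded in $L^2(S)$ by $C\|\theta\|_{H^r}\|\psi\|_{H^{1/2}}$. So $[G(\eta),\theta]\psi=e_z\cdot\mathbf A(\nabla w+\phi\nabla\tilde\theta)|_{z=0}$ belongs to $H^{1/2}$ and depends regularly on $(\eta,\theta)$. This proves (i).

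For (ii), we work in the fluid domain. The variation of the potential is harmonic and has trace $-hB$. Moving the point of evaluation adds $h(\phi_{zz}-\nabla_x\eta\cdot\nabla_x\phi_z)-\nabla_xh\cdot\nabla_x\phi$, which equals $-\dv(hV)$ because $\phi_{zz}=-\Delta_x\phi$.

For (iii), note that $\mathbf A$ is a regular function of $\eta$ with values in $C^{n-r}$ above a slightly smaller set than $U$. Local boundary regularity bounds $\phi$ in $H^{n-r+1}$ near $U'\times\{0\}$. Applied on shrinking sets, it bounds each derivative of $\phi$ with respect to $(\eta,\psi)$ in the same way. We take traces and use that $H^{n-r-1}$ is an algebra.

For (iv), the harmonic extension of $u$ is smooth up to the given open set and has zero Cauchy data there. It vanishes by Holmgren's theorem and analyticity.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:tr}]
Let $\ad^\gamma\cA(u)$ denote the iterated commutator of $\cA(u)$ with the derivatives that form $\partial^\gamma$. It is the derivative $\partial_y^\gamma$ of $\cA(u(\cdot+y))$ at $y=0$. For $\gamma\neq0$ it is therefore a sum of terms
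\begin{equation}\label{faa}
d^n\cA(u)[\partial^{\gamma_1}u,\dots,\partial^{\gamma_n}u],\qquad \gamma_1+\dots+\gamma_n=\gamma,\quad\gamma_i\neq0 .
\end{equation}
Since $\sum(|\gamma_i|-j)_+\le(|\gamma|-j)_+$, its norm is at most $CN^{(|\gamma|-j)_+}$. Leibniz's formula $\partial^\alpha(\cA v)=\sum\binom\alpha\gamma(\ad^\gamma\cA)\partial^{\alpha-\gamma}v$ gives (i) for integer $s$. The general case follows by interpolation.

For (ii), consider a half-ball of radius $1/N$ in $S$, centered at a point of $\supp\theta\times\{0\}$, and rescale it to radius $1$. The rescaled matrix $\mathbf A$ is bounded in every $C^k$, and the potential of $v$ vanishes on the flat boundary. Boundary regularity gives $|\partial^\alpha G(\eta)v|\le C_\alpha N^{|\alpha|+(d+1)/2}\|v\|_{H^{1/2}}$ on $\supp\theta$, and (ii) follows.
\end{proof}

\section{Energy estimates for the linearized system}\label{A:en}

\begin{proof}[Proof of Lemma \ref{L:en}]
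Replacing $U$ by $U-(\bar\zeta,0)$ changes the source by $-(\bar F_1+\bar\zeta\dv V,\,a\bar\zeta)$. So we may assume that $\zeta$ and $F_1$ have zero mean. The energy
\[
E(U)=\int a\zeta^2+(G\varphi,\varphi)+\Big(\int\varphi\Big)^2
\]
is equivalent to $\|U\|_{0,0}^2$. In its derivative the terms $\pm2(a\zeta,G\varphi)$ cancel, and we get
\begin{align*}
\frac{dE}{dt}={}&\int(Da-a\dv V)\zeta^2+(G_t\varphi,\varphi)-2(G\varphi,V\cdot\nabla\varphi)\\
&+2\Big(\int\varphi\Big)\int\big(\varphi\dv V-(a-1)\zeta\big)+O\big(E^{1/2}\|F\|_{0,0}\big).
\end{align*}
Moreover,
\[
2(G\varphi,V\cdot\nabla\varphi)=\sum_j\big([G,V_j]\partial_j\varphi+V_j[G,\partial_j]\varphi,\varphi\big)-((\dv V)G\varphi,\varphi).
\]
By duality, $[G,V_j]$ is $O(\kappa)$ on $H^{-1/2}$. Also $[\partial_j,G]=dG(\eta)[\partial_j\eta]$ and $G_t=dG(\eta)[\eta_t]$. With \eqref{coef} and Lemma \ref{L:DN}(i), we obtain
\begin{equation}\label{basic}
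\Big|\frac{dE}{dt}\Big|\le C\kappa E+CE^{1/2}\|F\|_{0,0}.
\end{equation}

Let now $\sigma\in\{0,1\}$ and let $s$ be an integer. If $\sigma=0$, put $w_j=N^{-j}$. If $\sigma=1$, put $w_0=1$ and $w_j=\mu^2N^{1-j}$ for $j\ge1$. In both cases
\[
w_{j+1}\le\mu^2w_j,\qquad w_{i+j}=N^{1-i}w_{j+1}\quad(i\ge1).
\]
Up to constants, the quantity $\mathcal E=\sum_{|\alpha|\le s+\sigma}w_{|\alpha|}^2E(\partial^\alpha U)$ lies between $\mu^{4\sigma}\|U\|_{\sigma,s}^2$ and $\|U\|_{\sigma,s}^2$. We apply \eqref{basic} to $\partial^\alpha U$. The commutator $[\partial^\alpha,\cL]U$ is a sum of terms
\[
\big(\dv(\partial^\gamma V\,\partial^{\alpha'}\zeta)-(\ad^\gamma G)\partial^{\alpha'}\varphi,\ \ \partial^\gamma V\cdot\nabla\partial^{\alpha'}\varphi+\partial^\gamma a\,\partial^{\alpha'}\zeta\big),
\]
with $\gamma+\alpha'=\alpha$, $|\gamma|=i\ge1$ and $|\alpha'|=j$. By \eqref{coef}, $\partial^\gamma V$ and $\partial^\gamma a$ are $O(\kappa N^{i-1})$ in $H^r$. After multiplication by $w_{i+j}$, the terms that contain them are $O(\kappa\mathcal E^{1/2})$ in $\cH_{0,0}$. By \eqref{faa}, $\ad^\gamma G$ is $O(\kappa\mu^{-1}N^{i-1})$ from $H^1$ to $L^2$. So
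\[
w_{i+j}\|(\ad^\gamma G)\partial^{\alpha'}\varphi\|_{L^2}\le C\frac\kappa\mu w_{j+1}\big(\mu\|\partial^{\alpha'}\varphi\|_{H^{3/2}}+\mu^{-1}\|\partial^{\alpha'}\varphi\|_{H^{1/2}}\big)\le C\kappa\mathcal E^{1/2}.
\]
Thus $|\mathcal E'|\le C_s\kappa\mathcal E+C_s\mathcal E^{1/2}\|F\|_{\sigma,s}$. Since $\int\kappa\le C$, Gronwall's lemma gives the estimate. The other values of $\sigma$ and $s$ follow by interpolation for the propagator and Duhamel's formula.

Existence follows by adding a viscosity $-\epsilon\Delta U$ and letting $\epsilon\to0$. This adds at most $C\epsilon E$ to $dE/dt$, because
\[
2\int a\zeta\Delta\zeta\le\int(\Delta a)\zeta^2,\qquad 2(G\varphi,\Delta\varphi)\le\sum_j([\partial_j,[\partial_j,G]]\varphi,\varphi).
\]
Rough data are treated by density, and \eqref{basic} gives uniqueness for solutions with values in $\cH_{1,0}$, which is the only case we use.

For (ii), we differentiate $D\theta=q$ and use $\|\partial^\gamma V\|_{L^\infty}\le C\kappa N^{(|\gamma|-r)_+}$. Since $(i-r)_++(j+1-r)_+\le(i+j-r)_+$ for $i\ge1$ and $j\ge0$, Gronwall's lemma along the particles gives the result.
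\end{proof}

\section{The iteration scheme}\label{A:N}

\begin{proof}[Proof of Proposition \ref{P:N}]
For $u=(Y,f)$ and $Z=Z^\rho+Y$, put
\[
\Phi(u)=\big(Z_t-\cF(Z)+(0,P^\rho-\chi f),\ Y(0),\ Y(T)\big),\qquad y=(0,Z_0,Z_1).
\]
We must solve $\Phi(u)=y$. On the ball $\tn u_m\le\rho$, the first two derivatives of $\Phi$ are bounded from $\tn\cdot_m$ to $\tn\cdot_\nu$. If in addition $u=\Pi_Nu$, then $\tn{\Phi(u)}_{0,s}\le C_s$, by Lemma \ref{L:tr}(i). These bounds are pointwise in time, so they are uniform in $\rho$ and $T$.

Let $N_j=\rho^{-(3/2)^j}$ and $u_0=0$. Suppose that $u_j=\Pi_{N_j}u_j$ and $\tn{u_j}_m\le\rho$, and put
\[
h_j=\Pi_{N_j}y-\Phi(u_j),\qquad e_j=\tn{h_j}_\nu .
\]
Proposition \ref{P:lin}, with $N=N_j$, gives $v_j$ such that $d\Phi(u_j)v_j=h_j$. We define $u_{j+1}=u_j+\Pi_{N_{j+1}}v_j$. Assume $\delta\le1$ and let $A=2m+\nu$. By \eqref{right}, $\tn{v_j}_0\le CN_j^\nu e_j$ and $\tn{v_j}_{0,s}\le C_sN_j^\nu$. Since $N_{j+1}=N_j^{3/2}$, for $s\ge m$ we deduce
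\begin{equation}\label{vj}
\tn{\Pi_{N_{j+1}}v_j}_m\le CN_j^Ae_j,\qquad \tn{(1-\Pi_{N_{j+1}})v_j}_m\le C_sN_j^{A-s/2}.
\end{equation}
As long as $u_{j+1}$ stays in the ball, Taylor's formula gives
\begin{equation}\label{ej}
e_{j+1}\le CN_j^{2A}e_j^2+C_sN_j^{A-s/2}+N_j^{\nu-\sigma}\tn y_\sigma .
\end{equation}

Take $\beta=4A+2$, $s=2A+3\beta+2$ and $\sigma=\nu+2\beta$. By (a), $e_0\le N_0^{-\beta}$ if $\rho$, and then $\delta$, are small. Suppose that $e_i\le N_i^{-\beta}$ for $i\le j$. By \eqref{vj}, $\tn{u_{j+1}}_m\le C\sum_iN_i^{A-\beta}\le\rho$. By \eqref{ej}, $e_{j+1}\le CN_j^{-1}N_{j+1}^{-\beta}\le N_{j+1}^{-\beta}$. Both inequalities hold once $\rho$ is small, independently of $j$. So the scheme is well defined, and $u_j$ converges in $\tn\cdot_m$ to a solution of $\Phi(u)=y$.

If $Z_0$ and $Z_1$ are smooth, then \eqref{ej} holds for all $s$ and $\sigma$. A bound $e_j=O(N_j^{-\beta'})$ with $\beta'\ge\beta$ then implies the same bound with the exponent $\frac43(\beta'-A)\ge\beta'+\frac23$. Hence $e_j$ decays faster than every power of $N_j$. Since $\tn{\Pi_{N_{j+1}}v_j}_{m'}\le C N_{j+1}^{m'}N_j^\nu e_j$, the sequence converges in every norm $\tn\cdot_{m'}$.
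\end{proof}

\end{document}
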